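\documentclass[reqno,a4paper,10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{icorollary}[itheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\mc}{\mathcal}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title{Shifts of finite type without characteristic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

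\begin{abstract}
A probability measure on a subshift is called characteristic if every automorphism preserves it. We show that in every dimension $d\geqslant 3$ there is a shift of finite type that is conjugate to the disjoint union of two copies of itself, and therefore has no characteristic measure. For $d\geqslant 4$, we obtain topologically mixing shifts of finite type without a characteristic measure. It follows that the existence of such a measure is undecidable. The construction uses a hierarchy of grids in which each inflation step is spread over many local moves. In dimension two, we prove that the automorphism group of a shift of finite type always preserves a probability measure on its space of components, so that no such self-duplication is possible. This yields a characteristic measure of maximal entropy whenever each component carries only finitely many ergodic measures of maximal entropy.
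\end{abstract}

\maketitle

\section{Introduction}

A \emph{shift of finite type} (SFT) is the set of all configurations of symbols on $\Z^d$ that obey a finite list of local rules. Its symmetries are the homeomorphisms that commute with all translations. They form a countable group, the \emph{automorphism group}, which can be very large. For a non-trivial mixing SFT on $\Z$, it contains every finite group and non-abelian free groups \cite{BLR}. We refer to \cite{LM} for background on symbolic dynamics, and to \cite{Hochman-aut,Salo} for automorphism groups in higher dimensions.

Frisch and Tamuz \cite{FT} call a probability measure \emph{characteristic} if it is invariant under the whole automorphism group. Any measure that is singled out by the dynamics alone has this property. The basic example is the unique \emph{measure of maximal entropy} (MME) of an irreducible SFT on $\Z$ \cite{Parry}. Hence, if a system has no characteristic measure, there is no way to select a measure on it that is compatible with conjugacy.

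It was shown in \cite{FT} that every $\Z$-subshift of zero entropy has a characteristic measure, and the authors asked whether this holds for all $\Z$-subshifts \cite[Question~1.3]{FT}. Positive answers have been obtained for language stable shifts \cite{CK}, for certain factors of these \cite{CKP}, and for period stable shifts \cite{CCKP}. In each of these three works, the subshift is approximated by SFTs, for which the problem is easy in dimension one. In the opposite direction, Frisch, Seward and Zucker \cite{FSZ} constructed minimal flows without characteristic measures, outside the symbolic setting.

In higher dimensions, the problem is non-trivial already for SFTs. The usual sources of characteristic measures are periodic points, a unique MME, and amenability of the automorphism group. None of these is available in general. There are SFTs without periodic points \cite{Berger,Robinson}, and even strongly irreducible SFTs can have several MMEs \cite{BS}. On the other hand, the standard tools for constructing SFTs do not readily give counterexamples. The theorems of Mozes \cite{Mozes} and Hochman \cite{Hochman-sim} realise a prescribed system as a factor of an SFT or of one of its subactions, but an automorphism of a factor need not lift.

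In this work, we construct SFTs without characteristic measures in all dimensions $d\geqslant 3$. We are not aware of an earlier example of finite type. Our first main result is that there is a $\Z^3$-SFT which is \emph{paradoxical}, in the sense that it is conjugate to two disjoint copies of itself. Such a shift has two automorphisms, of orders $2$ and $3$, that preserve no common probability measure. A paradoxical shift is never transitive, but one further dimension suffices to turn it into a topologically mixing example. As a consequence, no algorithm can decide whether a given SFT has a characteristic measure.

Our second main result shows that dimension three is optimal for paradoxical SFTs. The shift-invariant clopen sets split a subshift into \emph{components}, and these are permuted by the automorphisms. We prove that for every $\Z^2$-SFT this action preserves a probability measure. If each component carries only finitely many ergodic MMEs, we obtain a characteristic MME. We do not settle whether \emph{every} $\Z^2$-SFT has a characteristic measure.

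The paradoxical SFT is a geometric form of Hilbert's hotel. A configuration contains an infinite sequence of connected graphs $G_0,G_1,\ldots$, each of which stores one bit. Consecutive graphs run close to each other everywhere, so that a local rule can pass every bit on to the next graph and write a new bit on $G_0$. The difficulty is to fit all the graphs into $\Z^3$ with a finite alphabet. We use cubic grids whose mesh is repeatedly doubled. A grid of mesh comparable to $n$ has density of order $n^{1-d}$ in $\Z^d$, and we spend about $n$ graphs on doubling its mesh. The total density is therefore of order $\sum_n n^{2-d}$, summed over the powers of two, and this is finite precisely if $d\geqslant 3$. In the plane, an entropy argument shows that this divergence reflects a real obstruction.

\subsection*{Outline}
Section~\ref{SEC:prelim} fixes the notation and collects basic facts on components and entropy. The main results are stated in Section~\ref{SEC:main}. In Section~\ref{SEC:scaffolds}, we introduce scaffolds and show that each of them gives rise to a paradoxical SFT. A scaffold in $\Z^3$ is constructed in Section~\ref{SEC:inflation}. Section~\ref{SEC:mixing} contains the mixing examples and the undecidability result, and the planar case is treated in Section~\ref{SEC:plane}.

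\section{Preliminaries}
\label{SEC:prelim}

\subsection{Symbolic notation}

We write $e_1,\ldots,e_d$ for the standard basis of $\Z^d$ and set $\Lambda_n=\{-n,\ldots,n\}^d$. Two sites are \emph{neighbours} if they differ by some $\pm e_i$, and the resulting graph on $\Z^d$ is the \emph{lattice graph}. Given a finite alphabet $\mc A$, the group $\Z^d$ acts on the compact space $\mc A^{\Z^d}$ by the shifts $(\sigma^u x)_v=x_{u+v}$. A \emph{subshift} is a non-empty, closed and shift-invariant subset $X\subset\mc A^{\Z^d}$. It is a \emph{shift of finite type} if it is defined by forbidding finitely many finite patterns. It is \emph{topologically mixing} if, for all non-empty open $U,U'\subset X$, the set $U\cap\sigma^{-u}U'$ is non-empty for all but finitely many $u\in\Z^d$.

A map between subshifts is continuous and commutes with the shifts if and only if it is given by a local rule. A bijective map of this kind is a \emph{conjugacy}. Every SFT is conjugate to a \emph{nearest-neighbour} SFT, for which all forbidden patterns are pairs of letters at neighbouring sites. For such an SFT $X$, we call $z\in\mc A^{\Z^d}$ \emph{admissible on} $U\subset\Z^d$ if no forbidden pair occurs within $U$. By compactness, for every $\rho\in\N$ there is $R\geqslant\rho$ such that every configuration that is admissible on $\Lambda_R$ agrees on $\Lambda_\rho$ with a point of $X$.

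\subsection{Characteristic measures and components}

Let $\Aut(X)$ be the group of conjugacies from $X$ to itself. All measures are Borel probability measures, and $g\mu$ denotes the push-forward of $\mu$ under a map $g$.

\begin{definition}[\cite{FT}]
A measure $\mu$ on a subshift $X$ is \emph{characteristic} if $g\mu=\mu$ for all $g\in\Aut(X)$.
\end{definition}

A point is \emph{periodic} if its orbit is finite. If $X$ contains a periodic point, then the points with the same stabiliser form a finite $\Aut(X)$-invariant set, and the uniform measure on this set is characteristic.

\begin{definition}
Two points of $X$ lie in the same \emph{component} if they are not separated by any shift-invariant clopen subset of $X$. We denote the space of components by $K(X)$ and the quotient map by $\kappa\colon X\to K(X)$.
\end{definition}

The space $K(X)$ is compact, metrisable and zero-dimensional. We identify its clopen subsets with the shift-invariant clopen subsets of $X$. The group $\Aut(X)$ acts on $K(X)$ by homeomorphisms. Since there are only countably many clopen sets, every ergodic measure is carried by a single component.

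\begin{definition}
A subshift $X$ is \emph{paradoxical} if it is the disjoint union of two subshifts $X_0$ and $X_1$, each of which is conjugate to $X$.
\end{definition}

\begin{lemma}
\label{LEM:paradox}
If $X$ is paradoxical, there are $\alpha,\beta\in\Aut(X)$ of orders $2$ and $3$ that have no common invariant measure, either on $X$ or on $K(X)$.
\end{lemma}

\begin{proof}
Let $P_a\colon X\to X_a$ be a conjugacy for $a\in\{0,1\}$, and set $X_{1a}=P_1(X_a)$. Both $\{X_0,X_1\}$ and $\{X_0,X_{10},X_{11}\}$ are partitions of $X$ into shift-invariant clopen sets. Hence, the assignments
\[
\alpha\colon P_0x\mapsto P_1x\mapsto P_0x,
\qquad
\beta\colon P_0x\mapsto P_1P_0x\mapsto P_1P_1x\mapsto P_0x,
\]
with $x\in X$, define automorphisms. An $\alpha$-invariant measure gives mass $1/2$ to $X_0$, whereas a $\beta$-invariant measure gives it mass $1/3$.
\end{proof}

The maps $\alpha$ and $\beta$ are modelled on the prefix replacements that make up Thompson's group $V$; compare \cite{CFP}.

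\subsection{Entropy}

For finite partitions $\mc P,\mc Q$, we write $H_\mu(\mc P)$ for the Shannon entropy and $H_\mu(\mc P|\mc Q)=H_\mu(\mc P\vee\mc Q)-H_\mu(\mc Q)$ for the conditional entropy. If $\nu'\ll\nu$, their \emph{relative entropy} on $\mc P$ is
\[
D_{\mc P}(\nu'\|\nu)=\sum_{P\in\mc P}\nu'(P)\log\frac{\nu'(P)}{\nu(P)}.
\]
It is non-negative, it vanishes only if $\nu'$ and $\nu$ agree on $\mc P$, and it does not decrease when $\mc P$ is refined.

On a $\Z^d$-subshift, the entropy of a shift-invariant measure is an affine and upper semi-continuous function of the measure. The MMEs therefore form a non-empty compact convex set. Almost every ergodic component of an MME is again an MME. We refer to \cite{Keller} for these facts.

\section{Main results}
\label{SEC:main}

We start with the existence of paradoxical shifts of finite type.

\begin{itheorem}
\label{THM:paradoxical}
For every $d\geqslant3$, there is a paradoxical $\Z^d$-SFT. In particular, there is a $\Z^d$-SFT without a characteristic measure.
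\end{itheorem}

In these examples, the obstruction is visible on the space of components. The next result shows that characteristic measures can also fail to exist when there is only one component.

\begin{itheorem}
\label{THM:mixing}
For every $d\geqslant4$, there is a topologically mixing $\Z^d$-SFT without a characteristic measure.
\end{itheorem}

\begin{icorollary}
\label{COR:undecidable}
Let $d\geqslant3$. There is no algorithm that decides, given a finite list of forbidden patterns for a $\Z^d$-SFT, whether it has a characteristic measure. For $d\geqslant4$, this remains true if the SFT is promised to be topologically mixing.
\end{icorollary}

In dimension two, the space of components never gives an obstruction.

\begin{itheorem}
\label{THM:plane}
Let $X$ be a $\Z^2$-SFT. Then, every non-empty closed $\Aut(X)$-invariant subset of $K(X)$ carries an $\Aut(X)$-invariant measure.
\end{itheorem}

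Every $\Z$-SFT has a periodic point. Together with Lemma~\ref{LEM:paradox}, Theorems~\ref{THM:paradoxical} and~\ref{THM:plane} therefore show that a paradoxical $\Z^d$-SFT exists if and only if $d\geqslant3$. We also obtain a criterion for the existence of a characteristic measure that allows for infinitely many ergodic MMEs in total.

\begin{icorollary}
\label{COR:mme}
Let $X$ be a $\Z^2$-SFT such that each component carries at most finitely many ergodic MMEs of $X$. Then, $X$ has a characteristic measure of maximal entropy.
\end{icorollary}

\section{Scaffolds and paradoxical shifts}
\label{SEC:scaffolds}

\subsection{Coloured scaffolds}

We first isolate the local properties that are needed to move bits along a sequence of graphs. Throughout, $\dist$ denotes the path distance in a graph.

\begin{definition}
Let $m,r\in\N$ and $B=\Z^d\times\{0\}$. An \emph{$(m,r)$-scaffold} in $\Z^d$ consists of a graph with node set $W$, where $B\subset W\subset\Z^d\times\{0,\ldots,m\}$, and of two maps
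\[
p\colon W\to W\setminus B,\qquad c\colon W\setminus B\to W.
\]
A node $w=(v,i)$ has \emph{position} $\pos(w)=v$ and \emph{slot} $i$. We require the following.
\begin{enumerate}
\item[(S1)] If $w'$ is adjacent to $w$, or equal to $p(w)$ or $c(w)$, then $|\pos(w)-\pos(w')|_\infty\leqslant r$.
\item[(S2)] The graph induced on $B$ is the lattice graph, and no edge joins $B$ to $W\setminus B$.
\item[(S3)] If $w$ and $w'$ are adjacent, then $\dist(p(w),p(w'))\leqslant r$. If in addition $w,w'\notin B$, then $\dist(c(w),c(w'))\leqslant r$.
\item[(S4)] We have $\dist(c(p(w)),w)\leqslant r$ for all $w\in W$, and $\dist(p(c(w)),w)\leqslant r$ for all $w\in W\setminus B$.
\end{enumerate}
A \emph{colouring} of a scaffold is a map $\lambda\colon W\to\{0,1\}$ that takes equal values on adjacent nodes.
\end{definition}

Let $X(m,r)$ be the set of \emph{all} coloured $(m,r)$-scaffolds in $\Z^d$, with $\Z^d$ acting by translation of positions.

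\begin{prop}
\label{PROP:scaffold}
If there is an $(m,r)$-scaffold in $\Z^d$, then $X(m,r)$ is a paradoxical SFT.
\end{prop}

\begin{proof}
We encode a coloured scaffold as follows. The letter at $v\in\Z^d$ lists the nodes $w$ at position $v$ and their colours. For each such $w$, it also records the slot and the relative position of every node adjacent to $w$, of $p(w)$, and of $c(w)$ if $w\notin B$. By (S1), finitely many letters suffice.

A configuration of these letters encodes a coloured scaffold precisely if slot $0$ is occupied at every site, all recorded nodes are present, adjacency is symmetric, $p$ avoids slot $0$, adjacent nodes have the same colour, and (S2)--(S4) hold. Each instance of these conditions concerns the letters within distance $r(r+2)$ of some site. Every scaffold has a constant colouring, so $X=X(m,r)$ is non-empty. Hence, $X$ is an SFT.

Since $B$ is connected, every colouring is constant on $B$. Let $X_a$ be the set of points for which this constant is $a\in\{0,1\}$. The sets $X_0$ and $X_1$ are closed and shift-invariant, and they partition $X$.

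We define maps $P_a\colon X\to X_a$ and $Q\colon X\to X$ that keep the scaffold and replace the colouring $\lambda$ by
\[
(P_a\lambda)(w)=\begin{cases}a&\text{if }w\in B,\\ \lambda(c(w))&\text{if }w\notin B,\end{cases}
\qquad
(Q\lambda)(w)=\lambda(p(w)).
\]
A colouring takes equal values on any two nodes at finite distance. Thus, $P_a\lambda$ and $Q\lambda$ are colourings by (S2) and (S3). Both maps are given by local rules, due to (S1). By (S4), we have
\[
(QP_a\lambda)(w)=\lambda(c(p(w)))=\lambda(w)
\]
for all $w\in W$, and $(P_aQ\lambda)(w)=\lambda(p(c(w)))=\lambda(w)$ for all $w\notin B$. On $B$, the colouring $P_aQ\lambda$ equals $a$. Therefore, $QP_a$ is the identity on $X$ and $P_aQ$ is the identity on $X_a$, so $P_a$ is a conjugacy.
\end{proof}

\begin{remark}
By (S2)--(S4), the map $p$ induces a bijection from the set of connected components of the graph onto the same set with $B$ removed. The iterated images of $B$ are thus infinitely many distinct connected components, which are the rooms of Hilbert's hotel. The local rules do not have to enforce any particular hierarchy. A hierarchy is needed only to show that they can be satisfied.
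\end{remark}

\subsection{Sequences of networks}

A \emph{network} in $\Z^d$ is a graph $G$ together with a map $\pos$ from its nodes to $\Z^d$, such that adjacent nodes have equal or neighbouring positions. The map $\pos$ need not be injective. The lattice graph is a network in the obvious way.

\begin{definition}
\label{DEF:equivalent}
Two networks $G,G'$ are \emph{$r$-equivalent} if there are maps $p\colon G\to G'$ and $c\colon G'\to G$ between their node sets such that
\begin{enumerate}
\item $p$ and $c$ change positions by at most $r$ in the maximum norm;
\item $p$ and $c$ send adjacent nodes to nodes at path distance at most $r$;
\item $c\circ p$ and $p\circ c$ move every node by a path distance of at most $r$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{LEM:sequence}
Let $(G_k)_{k\geqslant0}$ be networks in $\Z^d$, where $G_0$ is the lattice graph. Assume that $G_k$ and $G_{k+1}$ are $r$-equivalent for all $k$, and that every site is the position of at most $m$ nodes of the disjoint union $\bigsqcup_{k\geqslant1}G_k$. Then, there is an $(m,r)$-scaffold in $\Z^d$.
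\end{lemma}

\begin{proof}
Take the disjoint union of all $G_k$. Assign slot $0$ to the nodes of $G_0$, and assign distinct slots in $\{1,\ldots,m\}$ to the remaining nodes at each site. Let $p$ act on $G_k$, and $c$ on $G_{k+1}$, by the maps that make $G_k$ and $G_{k+1}$ equivalent. Property (S2) holds by construction, and (S1), (S3) and (S4) follow from the three conditions in Definition~\ref{DEF:equivalent}.
\end{proof}

\section{Inflation by local moves}
\label{SEC:inflation}

In this section, $d=3$. We pass from the cubic grid of mesh $4n$ to the grid of mesh $8n$ in $2n$ steps. Deleting lines is not allowed, because an edge may only be removed if its endpoints remain joined by a short path. Instead, we slide the parallel lines together in groups of four, and then zip each group into a single line. Meanwhile, the whole grid drifts through space, which keeps the different networks apart.

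\subsection{The networks}

Let $n\in\{1,2,4,\ldots\}$ be a power of two and let $s\in\{0,\ldots,2n\}$. For $a\in\Z$, set
\[
f_{n,s}(a)=\begin{cases}4na&\text{if $a$ is even},\\ 4na-4\min\{s,n\}&\text{if $a$ is odd}.\end{cases}
\]
In particular,
\begin{equation}
\label{EQ:collapsed}
f_{n,s}(a)=8n\lfloor a/2\rfloor=f_{2n,0}(\lfloor a/2\rfloor)\quad\text{for }s\geqslant n.
\end{equation}
With $\omega=(1,1,0)$ and $\eta=(0,1,1)$, the \emph{drift} is
\[
\delta_{n,s}=\begin{cases}(n+s)\,\omega+n\,\eta&\text{if }s\leqslant n,\\ 2n\,\omega+s\,\eta&\text{if }s\geqslant n.\end{cases}
\]
The two expressions agree for $s=n$, and $\delta_{n,2n}=\delta_{2n,0}$.

The network $G_{n,s}$ has node set $\{1,2,3\}\times\Z^3$, and positions
\[
\pos(i,z)=\delta_{n,s}+z_ie_i+\sum_{j\neq i}f_{n,s}(z_j)\,e_j.
\]
Thus, $(i,z)$ lies on a line in direction $e_i$. The coordinates $z_j$ with $j\neq i$ label the line, and $z_i$ runs along it. For $a\in\Z^3$, let $J_i(a)$ be the node $(i,z)$ with
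\[
z_i=f_{n,s}(a_i),\qquad z_j=a_j\quad\text{for }j\neq i.
\]
The nodes $J_1(a),J_2(a),J_3(a)$ have the same position, and we call them a \emph{junction}. Two distinct nodes $(i,z)$ and $(i,z')$ are \emph{twins} if $z_i=z_i'$ and $\lfloor z_j/2\rfloor=\lfloor z'_j/2\rfloor$ for $j\neq i$. By \eqref{EQ:collapsed}, twins have the same position if $s\geqslant n$. The edges of $G_{n,s}$ are the following.
\begin{enumerate}
\item[(E1)] Every node $(i,z)$ is adjacent to $(i,z+e_i)$.
\item[(E2)] The three nodes of every junction are pairwise adjacent.
\item[(E3)] If $s>n$, twins $(i,z),(i,z')$ are adjacent whenever $z_i \bmod 8n$ lies in $\{0,\ldots,8(s-n)-1\}$.
\end{enumerate}

\begin{lemma}
\label{LEM:step}
For $0\leqslant s<2n$, the networks $G_{n,s}$ and $G_{n,s+1}$ are $17$-equivalent.
\end{lemma}

\begin{proof}
We take $p$ and $c$ to be the identity on the common node set. Positions change by at most $5$. It remains to show that the endpoints of every edge of either network have distance at most $17$ in the other one. The edges (E1) are the same in both.

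Suppose that $s<n$. Neither network has edges of type (E3). Since $|f_{n,s+1}-f_{n,s}|\leqslant4$, the nodes $J_i(a)$ of the two networks are at most four edges of type (E1) apart. Hence, an edge of type (E2) in one network can be replaced by a path of length at most $4+1+4$ in the other.

Now suppose that $s\geqslant n$. The junctions do not change, and $G_{n,s+1}$ is obtained from $G_{n,s}$ by adding edges. A new edge joins twins $(i,z),(i,z')$ with
\[
z_i\bmod 8n\in\{8(s-n),\ldots,8(s-n)+7\}.
\]
If $s>n$, we decrease the running coordinate of both nodes by at most $8$ and arrive at twins that are adjacent in $G_{n,s}$. This gives a path of length at most $8+1+8$.

If $s=n$, we decrease the running coordinate by at most $7$ and arrive at a value $8nb=f_{n,n}(2b)$ with $b\in\Z$. The resulting twins are $J_i(a)$ and $J_i(a')$, where $a_i=a'_i=2b$ and $f_{n,n}(a_j)=f_{n,n}(a'_j)$ for all $j$. Write $\{1,2,3\}=\{i,j,l\}$, and let $a''$ be obtained from $a$ by replacing $a_j$ with $a'_j$. Then, $J_j(a)=J_j(a'')$ and $J_l(a'')=J_l(a')$. Therefore,
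\[
J_i(a),\quad J_j(a)=J_j(a''),\quad J_l(a'')=J_l(a'),\quad J_i(a')
\]
is a path of three edges of type (E2). In total, we obtain a path of length at most $7+3+7$.
\end{proof}

\begin{lemma}
\label{LEM:rescale}
The networks $G_{n,2n}$ and $G_{2n,0}$ are $1$-equivalent.
\end{lemma}

\begin{proof}
Let $p$ act on $(i,z)$ by replacing $z_j$ with $\lfloor z_j/2\rfloor$ for both $j\neq i$, and let $c$ act by replacing $z_j$ with $2z_j$ for both $j\neq i$. By \eqref{EQ:collapsed} and $\delta_{n,2n}=\delta_{2n,0}$, both maps preserve positions. They send edges of type (E1) to edges of type (E1). Moreover, $p(J_i(a))=J_i(\lfloor a/2\rfloor)$ and $c(J_i(a))=J_i(2a)$, with coordinatewise rounding, so the same holds for type (E2). The endpoints of an edge of type (E3) have the same image under $p$. Finally, $p\circ c$ is the identity, and $c\circ p$ sends every node to itself or to a twin. All twins are adjacent in $G_{n,2n}$.
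\end{proof}

\subsection{Bounded overlap}

The drift was chosen such that the scale $n$ of a node can be recovered from its position.

\begin{lemma}
\label{LEM:overlap}
Every site of $\Z^3$ is the position of at most $24$ nodes of $\bigsqcup_{n,s}G_{n,s}$.
\end{lemma}

\begin{proof}
Fix $y\in\Z^3$ and $i\in\{1,2,3\}$. For $u\in\Z^3$, let $\bar u\in\Z^2$ be obtained by deleting the $i$-th coordinate. For each value of $i$, we have $\det(\bar\omega,\bar\eta)=1$. Fix also $\varepsilon\in\{0,1\}^2$, and consider the nodes $(i,z)$ of the networks $G_{n,s}$ that have position $y$ and satisfy $\bar z\equiv\varepsilon\pmod 2$. We show that there is at most one such node with $s\leqslant n$, and at most one with $s>n$. This gives the bound $3\cdot4\cdot2$. Since $f_{n,s}$ is injective on each parity class, the node is determined by $n$ and $s$. It therefore suffices to recover these two numbers.

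If $s\leqslant n$, we set $q=\bar\omega-4\varepsilon$ and obtain
\[
\bar y=4n\bar z+sq+n(\bar\omega+\bar\eta).
\]
Since $q\equiv\bar\omega\pmod4$, both $\det(q,\bar\omega+\bar\eta)$ and $\det(q,\bar\eta)$ are congruent to $1$ modulo $4$. Hence,
\[
\det(q,\bar y)\equiv n\pmod{4n},\qquad \det(\bar y,\bar\eta)\equiv s\det(q,\bar\eta)+n\pmod{4n}.
\]
By the first congruence, $n$ is the largest power of two that divides $\det(q,\bar y)$. Since $\det(q,\bar\eta)$ is odd, the second congruence determines $s$ modulo $4n$, and hence it determines $s$.

If $s>n$, then \eqref{EQ:collapsed} gives $\bar y\equiv2n\bar\omega+s\bar\eta\pmod{8n}$. Thus,
\[
\det(\bar y,\bar\eta)\equiv2n\pmod{8n},\qquad\det(\bar\omega,\bar y)\equiv s\pmod{8n}.
\]
Again, the first congruence determines $n$ and the second determines $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:paradoxical}]
Let $G_0$ be the lattice graph on $\Z^3$. The network $G_{1,0}$ is connected, because every line passes through a junction and the junctions with indices $a$ and $a+e_i$ are joined by a line. The group $4\Z^3$ acts on both $G_0$ and $G_{1,0}$ by graph automorphisms that translate positions. On $G_{1,0}$, the element $4b$ adds $4b_i$ to the running coordinate of $(i,z)$ and $b_j$ to each label $z_j$. Both actions are free and have finitely many orbits of nodes and of edges. We choose arbitrary equivariant maps $p\colon G_0\to G_{1,0}$ and $c\colon G_{1,0}\to G_0$. The quantities that have to be bounded in Definition~\ref{DEF:equivalent} are finite and constant on orbits. Hence, $G_0$ and $G_{1,0}$ are $r$-equivalent for some $r\geqslant17$.

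By Lemmas~\ref{LEM:step}, \ref{LEM:rescale} and~\ref{LEM:overlap}, the sequence
\[
G_0,\quad G_{1,0},G_{1,1},G_{1,2},\quad G_{2,0},\ldots,G_{2,4},\quad G_{4,0},\ldots,G_{4,8},\quad\ldots
\]
satisfies the assumptions of Lemma~\ref{LEM:sequence} with $m=24$. By Proposition~\ref{PROP:scaffold}, $X(24,r)$ is a paradoxical $\Z^3$-SFT. For $d>3$, we extend its configurations to be constant in the remaining $d-3$ directions. The result is again a paradoxical SFT. The last assertion follows from Lemma~\ref{LEM:paradox}.
\end{proof}

\section{Mixing examples and undecidability}
\label{SEC:mixing}

To obtain mixing, we write independent points of a given SFT on a family of flexible sheets. The idea of improving mixing properties by distorting the underlying lattice has been used before; compare the work of Gangloff and Sablik \cite{GS}.

Let $X\subset\mc A^{\Z^d}$ be a nearest-neighbour SFT. We add a blank letter to $\mc A$, and call a site \emph{occupied} if it carries a letter from $\mc A$. Let $\widehat X$ be the SFT on $\Z^d\times\Z$ given by the following rules.
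\begin{enumerate}
\item[(R1)] In each column $\{v\}\times\Z$, distinct occupied sites have distance at least $5$, and among any seven consecutive sites at least one is occupied.
\item[(R2)] If $(v,t)$ is occupied and $v'$ is a neighbour of $v$, there is an occupied site $(v',t')$ with $|t-t'|\leqslant1$. The two letters, placed at $v$ and $v'$, do not form a forbidden pair of $X$.
\end{enumerate}
By (R1), the site $(v',t')$ in (R2) is unique, and (R2) defines increasing bijections between the occupied sites of neighbouring columns. Following these bijections around a unit square of $\Z^d$ changes the height by at most $4$, and hence leads back to the starting point. The occupied sites therefore split into \emph{sheets}, which are the graphs of functions $t_k\colon\Z^d\to\Z$, indexed in increasing order by $k\in\Z$. The letters on the $k$-th sheet form a point $x^k\in X$. Since $t_{k+1}-t_k$ takes values in $\{5,6,7\}$, the function
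\[
F(v,k)=t_k(v)-6k
\]
is $1$-Lipschitz on $\Z^{d+1}$ with respect to the $\ell^1$-norm. Conversely, every $1$-Lipschitz function $F\colon\Z^{d+1}\to\Z$ and every sequence $(x^k)_{k\in\Z}$ in $X$ define a point of $\widehat X$.

\begin{prop}
\label{PROP:sheets}
The SFT $\widehat X$ is topologically mixing. If $\widehat X$ has a characteristic measure, then so does $X$.
\end{prop}

\begin{proof}
Let $y,y'\in\widehat X$ have Lipschitz functions $F,F'$, and fix a finite window in $\Z^{d+1}$. Choose $N$ such that the columns that meet the window have their base in $\{-N,\ldots,N\}^d$ and such that, in both $y$ and $y'$, the window lies between the sheets with indices $-N$ and $N$. The restriction of $y$ to the window is then determined by the values of $F$ on $\Lambda=\{-N,\ldots,N\}^{d+1}$ and by the points on the sheets $-N,\ldots,N$. The same holds for $y'$. Let $M$ be a bound for $|F|$ and $|F'|$ on $\Lambda$.

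Given $u=(v,t)\in\Z^{d+1}$, choose an integer $k$ with $|k|>2N$ and $|t-6k|\leqslant6(2N+1)$. On the disjoint sets $\Lambda$ and $\Lambda+(v,k)$, we define
\[
F''(z)=F(z),\qquad F''(z+(v,k))=F'(z)+t-6k,\qquad\text{for }z\in\Lambda.
\]
This function is $1$-Lipschitz as soon as
\[
2M+6(2N+1)\leqslant|v|_1+|k|-2(d+1)N.
\]
Since $|k|\geqslant|t|/6-(2N+1)$, this holds for all but finitely many $u$. In this case, $F''$ has the integer-valued $1$-Lipschitz extension $z\mapsto\min_{z'}(F''(z')+|z-z'|_1)$, where $z'$ runs over its domain. For $|j|\leqslant N$, we copy the point on the $j$-th sheet of $y$ to sheet $j$, and the point on the $j$-th sheet of $y'$ to sheet $k+j$. These sheets are distinct because $|k|>2N$. We fill all other sheets with arbitrary points of $X$. The resulting $y''\in\widehat X$ agrees with $y$ on the window, and $\sigma^uy''$ agrees with $y'$ on the window. This proves mixing.

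For $g\in\Aut(X)$, let $\widehat g$ be the map that keeps the sheets and applies $g$ to the point on each of them. It is given by a local rule and has the inverse $\widehat{g^{-1}}$, so $\widehat g\in\Aut(\widehat X)$. Let $\pi(y)\in X$ be the point on the lowest sheet of $y$ that meets the column $\{0\}\times\Z$ at a non-negative height. The map $\pi\colon\widehat X\to X$ is continuous and satisfies $\pi\circ\widehat g=g\circ\pi$. If $\mu$ is characteristic on $\widehat X$, it follows that $\pi\mu$ is characteristic on $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:mixing}]
Apply Proposition~\ref{PROP:sheets} to a nearest-neighbour presentation of a paradoxical $\Z^{d-1}$-SFT.
\end{proof}

For undecidability, we use the following strengthening of Berger's theorem. Recall that the tilings by a finite set of Wang tiles are defined by nearest-neighbour rules on $\Z^2$.

\begin{theorem}[\cite{GK}]
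\label{THM:GK}
There is no algorithm that halts on every finite set of Wang tiles, accepts all sets that admit a doubly periodic tiling of the plane, and rejects all sets that admit no tiling.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{COR:undecidable}]
Fix $d\geqslant3$ and a paradoxical nearest-neighbour $\Z^d$-SFT $X$. For a set $\tau$ of Wang tiles, let $Y_\tau$ be the possibly empty set of its tilings, extended to be constant in the last $d-2$ directions. Taking disjoint alphabets and forbidding mixed pairs, we can compute nearest-neighbour rules for the SFT $Z_\tau=X\sqcup Y_\tau$. We can also compute the rules for the mixing $\Z^{d+1}$-SFT $\widehat{Z_\tau}$.

If $\tau$ admits no tiling, then $Z_\tau=X$ and $\widehat{Z_\tau}=\widehat X$, so neither has a characteristic measure. If $\tau$ admits a doubly periodic tiling, then $Z_\tau$ has a periodic point. Writing this point on every sheet, with $F=0$, gives a periodic point of $\widehat{Z_\tau}$. In this case, both shifts have a characteristic measure. The two assertions now follow from Theorem~\ref{THM:GK}.
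\end{proof}

\section{Invariant measures in the planar case}
\label{SEC:plane}

Let $X\subset\mc A^{\Z^2}$ be an SFT. Since the statements to be proved are invariant under conjugacy, we assume that $X$ is a nearest-neighbour SFT. Fix a finite set $S\subset\Aut(X)$ that contains the identity and satisfies $S=S^{-1}$. Given a finite partition $\mc P$ of $X$ into shift-invariant clopen sets, we set
\[
\mc P_n=\bigvee_{g\in S^n}g^{-1}\mc P,
\]
where $S^n$ is the set of products of $n$ elements of $S$. We also regard $\mc P_n$ as a partition of $K(X)$.

\subsection{Reading components on a line}

The element of $\mc P_n$ that contains a point is clearly determined by a square whose side length is linear in $n$. We show that a single row of such a square suffices. The proof pastes two configurations together, as is common in arguments against soficity; compare \cite{KM}. The pasted configuration need not belong to $X$, but it remains admissible near the origin for long enough.

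\begin{lemma}
\label{LEM:segment}
There is $R\in\N$, depending on $S$ and $\mc P$, such that the following holds for all $n\in\N$. If $x,y\in X$ agree at all sites $(j,0)$ with $|j|\leqslant2(n+1)R$, then they lie in the same element of $\mc P_n$.
\end{lemma}

\begin{proof}
Let $\chi(x)\in\mc P$ be the element that contains $x$. Choose $\rho$ such that $\chi(x)$ and the letters $(gx)_0$ with $g\in S$ are determined by the restriction of $x\in X$ to $\Lambda_\rho$. We extend these local rules arbitrarily to all patterns on $\Lambda_\rho$. Applying them at every site gives shift-commuting maps
\[
\tilde g\colon\mc A^{\Z^2}\to\mc A^{\Z^2},\qquad\tilde\chi\colon\mc A^{\Z^2}\to\mc P^{\Z^2}.
\]
For $x\in X$, we have $\tilde gx=gx$. Moreover, $\tilde\chi(x)$ is constant with value $\chi(x)$, because the elements of $\mc P$ are shift-invariant.

Choose $R>\rho$ such that every configuration that is admissible on $\Lambda_R$ agrees on $\Lambda_{\rho+1}$ with a point of $X$. Let $z$ be admissible on $\Lambda_N$ for some $N\geqslant R$, and let $v\in\Lambda_{N-R}$. Then, $z$ agrees on $v+\Lambda_{\rho+1}$ with some $x'\in X$. Hence, $\tilde gz$ agrees with $gx'$ on $v+\Lambda_1$, and $\tilde\chi(z)$ is constant on $v+\Lambda_1$. It follows that
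\begin{equation}
\label{EQ:shrink}
\tilde gz\text{ is admissible on }\Lambda_{N-R}\text{ for all }g\in S,\quad\text{and}\quad\tilde\chi(z)\text{ is constant on }\Lambda_{N-R}.
\end{equation}

Now let $x,y$ be as in the statement and set $M=(n+1)R$. Let $z$ agree with $x$ on all rows of non-negative index and with $y$ on all other rows. On any two neighbouring sites of $\Lambda_{2M}$, the configuration $z$ agrees with $x$ or with $y$. Thus, $z$ is admissible on $\Lambda_{2M}$. Given $g=g_1\cdots g_n$ with $g_1,\ldots,g_n\in S$, we set $\Phi=\tilde\chi\circ\tilde g_1\circ\cdots\circ\tilde g_n$. Applying \eqref{EQ:shrink} a total of $n+1$ times, we see that $\Phi(z)$ is constant on $\Lambda_M$. The local rule of $\Phi$ has radius $(n+1)\rho<M$, and therefore
\[
\chi(gx)=\Phi(x)_{(0,M)}=\Phi(z)_{(0,M)}=\Phi(z)_{(0,-M)}=\Phi(y)_{(0,-M)}=\chi(gy).
\]
Since $g\in S^n$ was arbitrary, the claim follows.
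\end{proof}

Information that is repeated in every segment of a row can only make up a vanishing fraction of the length of the segment.

\begin{prop}
\label{PROP:sublinear}
Every measure $\nu$ on $K(X)$ satisfies $\lim_{n\to\infty}H_\nu(\mc P_n)/n=0$.
\end{prop}

\begin{proof}
Since $\kappa$ is a continuous surjection, there is a measure $\mu$ on $X$ with $\kappa\mu=\nu$. The map $\kappa$ is constant on orbits, so after averaging over shifts and passing to a limit we can assume that $\mu$ is shift-invariant. Let $\mc R_\ell$ be the partition of $X$ according to the letters at $(1,0),\ldots,(\ell,0)$, and let $h=\lim_{\ell\to\infty}H_\mu(\mc R_\ell)/\ell$.

Fix $n$. Since the elements of $\mc P_n$ are shift-invariant, the sequence $\ell\mapsto H_\mu(\mc R_\ell|\mc P_n)$ is subadditive. It differs from $H_\mu(\mc R_\ell)$ by at most $\log\#\mc P_n$, so its growth rate is also $h$. By Fekete's lemma,
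\[
H_\mu(\mc R_\ell|\mc P_n)\geqslant\ell h\quad\text{for all }\ell\in\N.
\]
Let $\ell=4(n+1)R+1$. By Lemma~\ref{LEM:segment} and shift-invariance, $\mc R_\ell$ refines $\mc P_n$. Hence,
\[
H_\nu(\mc P_n)=H_\mu(\mc R_\ell)-H_\mu(\mc R_\ell|\mc P_n)\leqslant H_\mu(\mc R_\ell)-\ell h.
\]
The right-hand side is $o(\ell)$ by the definition of $h$, and $\ell$ grows linearly with $n$.
\end{proof}

\subsection{Stationary measures}

A measure $\nu$ on $K(X)$ is \emph{$S$-stationary} if $\nu=\frac1{\#S}\sum_{g\in S}g\nu$. The next argument is based on the entropy of stationary measures, which goes back to Furstenberg \cite{Furstenberg}.

\begin{prop}
\label{PROP:stationary}
Every $S$-stationary measure $\nu$ on $K(X)$ satisfies $g\nu=\nu$ for all $g\in S$.
\end{prop}

\begin{proof}
Let $\mc P$ be a finite clopen partition of $K(X)$. By stationarity, we have $g\nu\ll\nu$ for all $g\in S$, and
\[
H_\nu(\mc P_{n+1})=\frac1{\#S}\sum_{g\in S}\Bigl(H_{g\nu}(\mc P_{n+1})+D_{\mc P_{n+1}}(g\nu\|\nu)\Bigr).
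\]
Since $S^n\subset S^{n+1}g$, the partition $g^{-1}\mc P_{n+1}$ refines $\mc P_n$, and so $H_{g\nu}(\mc P_{n+1})\geqslant H_\nu(\mc P_n)$. Since $\mc P_{n+1}$ refines $\mc P$, we obtain
\[
H_\nu(\mc P_{n+1})-H_\nu(\mc P_n)\geqslant\frac1{\#S}\sum_{g\in S}D_{\mc P}(g\nu\|\nu)
\]
for all $n\in\N$. The right-hand side does not depend on $n$, so it vanishes by Proposition~\ref{PROP:sublinear}. Thus, $g\nu$ and $\nu$ agree on $\mc P$ for all $g\in S$. As $\mc P$ was arbitrary, they agree on all clopen sets and are therefore equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:plane}]
Let $L\subset K(X)$ be non-empty, closed and $\Aut(X)$-invariant. For every $S$ as above, the continuous affine map $\nu\mapsto\frac1{\#S}\sum_{g\in S}g\nu$ has a fixed point among the measures on $L$. By Proposition~\ref{PROP:stationary}, the compact set of measures on $L$ that are invariant under all elements of $S$ is non-empty. Every finite subset of $\Aut(X)$ is contained in some $S$. By the finite intersection property, there is a measure on $L$ that is invariant under $\Aut(X)$.
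\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR:mme}]
Let $\mc E$ be the Borel set of ergodic MMEs of $X$, and let $\theta\colon\mc E\to K(X)$ assign to each of them the component that carries it. The map $\theta$ is continuous and $\Aut(X)$-equivariant. By ergodic decomposition, its image $L$ is the set of all components that carry an MME of $X$. The set of MMEs is compact, so $L$ is closed. It is also non-empty and $\Aut(X)$-invariant. By Theorem~\ref{THM:plane}, there is an $\Aut(X)$-invariant measure $\nu$ on $L$.

For $C\in L$, let $\mu_C$ be the uniform average of the finitely many measures in $\theta^{-1}(C)$. By the Lusin--Novikov theorem \cite[Thm.~18.10]{Kechris}, the domain of a countable-to-one Borel map splits into countably many Borel sets on which the map is injective. Applied to $\theta$, this shows that $C\mapsto\mu_C$ is a Borel map. The measure $\mu=\int_L\mu_C\,\mathrm d\nu(C)$ is an MME, because the MMEs form a compact convex set. For all $g\in\Aut(X)$, we have $g\mu_C=\mu_{gC}$ and $g\nu=\nu$, and hence $g\mu=\mu$.
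\end{proof}

\begin{remark}
Lemma~\ref{LEM:segment} uses that the function $\chi$ is both locally constant and shift-invariant. It gives no information on how $\Aut(X)$ permutes the ergodic measures within a single component. We do not know whether every $\Z^2$-SFT has a characteristic measure, whether Theorem~\ref{THM:mixing} holds for $d=3$, or whether there is a minimal SFT without a characteristic measure.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Berger}
R.~Berger, The undecidability of the domino problem, \emph{Mem. Amer. Math. Soc.} 66 (1966).

\bibitem{BLR}
M.~Boyle, D.~Lind and D.~Rudolph, The automorphism group of a shift of finite type, \emph{Trans. Amer. Math. Soc.} 306 (1988), 71--114.

\bibitem{BS}
R.~Burton and J.~E.~Steif, Non-uniqueness of measures of maximal entropy for subshifts of finite type, \emph{Ergodic Theory Dynam. Systems} 14 (1994), 213--235.

\bibitem{CFP}
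J.~W.~Cannon, W.~J.~Floyd and W.~R.~Parry, Introductory notes on Richard Thompson's groups, \emph{Enseign. Math.} 42 (1996), 215--256.

\bibitem{CCKP}
S.~Coles, V.~Cyr, B.~Kra and R.~Pavlov, Stable covers of subshifts, arXiv:2602.04097.

\bibitem{CK}
V.~Cyr and B.~Kra, Characteristic measures for language stable subshifts, arXiv:2101.12669.

\bibitem{CKP}
V.~Cyr, B.~Kra and S.~Petite, Strong approximations of shifts and the characteristic measures problem, arXiv:2307.06451.

\bibitem{FSZ}
J.~Frisch, B.~Seward and A.~Zucker, Minimal subdynamics and minimal flows without characteristic measures, \emph{Forum Math. Sigma} 12 (2024).

\bibitem{FT}
J.~Frisch and O.~Tamuz, Characteristic measures of symbolic dynamical systems, \emph{Ergodic Theory Dynam. Systems} 42 (2022), 1655--1661; arXiv:1908.02930.

\bibitem{Furstenberg}
H.~Furstenberg, Noncommuting random products, \emph{Trans. Amer. Math. Soc.} 108 (1963), 377--428.

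\bibitem{GS}
S.~Gangloff and M.~Sablik, Quantified block gluing for multidimensional subshifts of finite type: aperiodicity and entropy, \emph{J. Anal. Math.} 144 (2021), 21--118.

\bibitem{GK}
Yu.~Sh.~Gurevich and I.~O.~Koryakov, Remarks on Berger's paper on the domino problem, \emph{Siberian Math. J.} 13 (1972), 319--321.

\bibitem{Hochman-sim}
M.~Hochman, On the dynamics and recursive properties of multidimensional symbolic systems, \emph{Invent. Math.} 176 (2009), 131--167.

\bibitem{Hochman-aut}
M.~Hochman, On the automorphism groups of multidimensional shifts of finite type, \emph{Ergodic Theory Dynam. Systems} 30 (2010), 809--840.

\bibitem{KM}
S.~Kass and K.~Madden, A sufficient condition for non-soficness of higher-dimensional subshifts, \emph{Proc. Amer. Math. Soc.} 141 (2013), 3803--3816.

\bibitem{Kechris}
A.~S.~Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

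\bibitem{Keller}
G.~Keller, \emph{Equilibrium States in Ergodic Theory}, Cambridge University Press, 1998.

\bibitem{LM}
D.~Lind and B.~Marcus, \emph{An Introduction to Symbolic Dynamics and Coding}, Cambridge University Press, 1995.

\bibitem{Mozes}
S.~Mozes, Tilings, substitution systems and dynamical systems generated by them, \emph{J. Anal. Math.} 53 (1989), 139--186.

\bibitem{Parry}
W.~Parry, Intrinsic Markov chains, \emph{Trans. Amer. Math. Soc.} 112 (1964), 55--66.

\bibitem{Robinson}
R.~M.~Robinson, Undecidability and nonperiodicity for tilings of the plane, \emph{Invent. Math.} 12 (1971), 177--209.

\bibitem{Salo}
V.~Salo, Periodic points and residual finiteness of automorphism groups of subshifts, arXiv:2603.16591.

\end{thebibliography}

\end{document}
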